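\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{question}[thm]{Question}

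\begin{document}

\title[Effective birationality in positive characteristic]{Effective
  birationality for nef and big divisors in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Let $X$ be a normal projective variety of dimension $n$ over an
  algebraically closed field of positive characteristic, and let $L$
  be a nef and big Cartier divisor. We prove that $|2K_X+mL|$ defines
  a birational map for all $m \geq (3n)^{5n}$. The bound is independent
  of the characteristic, and there is no further condition on the
  singularities. The proof combines the trace of Frobenius with a zero
  estimate. It needs no Kodaira-type vanishing, no resolution of
  singularities and no minimal model program.

  As applications, we obtain effective birationality in all dimensions
  for minimal varieties of general type and weak Fano varieties of
  given Cartier index, and for polarized Calabi-Yau varieties. Those
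  of bounded volume are birationally bounded.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Effective results on adjoint linear systems, beginning with Demailly's
paper \cite{Dem93}, are among the basic tools for bounding complex
varieties. If $L$ is a nef and big Cartier divisor on a normal complex
projective variety $X$, the method of Angehrn and Siu shows that
$|K_X+mL|$ is birational once $m$ exceeds a quadratic function of
$\dim X$, see \cite{AS95} and \cite[sect.~5]{Kol97}. The proof passes
to a resolution and applies the Kawamata-Viehweg vanishing theorem.

In positive characteristic, resolutions are not known to exist and the
vanishing theorem is false. So is Fujita's conjecture, already for
surfaces \cite{GZZ22}. The problem considered here is whether nef and
big divisors nevertheless satisfy a birationality statement with
constants that depend on the dimension alone. We show that they do.

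\begin{thm}\label{thm:main}
  Let $X$ be a normal projective variety of dimension $n \geq 1$ over
  an algebraically closed field of characteristic $p>0$. Let $L$ be a
  nef and big Cartier divisor and $M$ a pseudo-effective Weil divisor
  on $X$. If $m \geq (3n)^{5n}$, then the linear system $|2K_X+mL+M|$
  is birational.
\end{thm}

The divisors $K_X$ and $M$ need not be $\Q$-Cartier. We use the
following conventions.

\begin{notation}
  Weil divisors have integral coefficients unless we speak of
  $\Q$-divisors. A $\Q$-divisor $D$ is \emph{big} if $aD \sim A+E$ for
  some integer $a \geq 1$, some ample Cartier divisor $A$ and some
  effective Weil divisor $E$. It is \emph{pseudo-effective} if $jD+A$
  is big for all $j \geq 1$ and all ample $A$. Effective divisors, big
  divisors and nef $\Q$-Cartier divisors are pseudo-effective. A sum
  of pseudo-effective divisors is pseudo-effective, and is big if one
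  of the summands is big. A linear system is \emph{birational} if the
  associated rational map is birational onto its image.
\end{notation}

Theorem~\ref{thm:main} is derived from a numerical criterion of
Angehrn-Siu type.

\begin{thm}\label{thm:criterion}
  Let $X$ be as in Theorem~\ref{thm:main}, set $c_n := (80n^5)^n$, and
  let $L$ be a nef $\Q$-Cartier $\Q$-divisor. Assume that there is a
  Zariski-dense set $\Sigma \subset X$ of closed points such that
  $$
  L^{\dim Z} \cdot Z \geq c_n
  $$
  for every subvariety $Z \subseteq X$ of positive dimension that
  meets $\Sigma$. If $B$ is a Weil divisor such that $B-L$ is big and
  $B-K_X$ is pseudo-effective, then $|K_X+B|$ is birational.
\end{thm}

If $L$ dominates the canonical class, the latter can be dropped from
the linear system.

\begin{cor}\label{cor:polarized}
  In the setup of Theorem~\ref{thm:main}, assume that $L-K_X$ is
  pseudo-effective. Then $|mL+M|$ and $|K_X+mL+M|$ are birational for
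  all $m \geq (3n)^{5n}$. In particular, the following holds for any
  normal projective $n$-fold $X$ and any integer $r \geq 1$.
  \begin{enumerate}
  \item If $rK_X$ is Cartier, nef and big, then $|jK_X|$ is birational
    for $j \geq r(3n)^{5n}$.
  \item If $-rK_X$ is Cartier, nef and big, then $|-jK_X|$ is
    birational for $j \geq r(3n)^{5n}$.
  \item If $-K_X$ is pseudo-effective, for instance if $K_X$ is
    $\Q$-Cartier and numerically trivial, then $|mL|$ is birational
    for every nef and big Cartier divisor $L$ and all
    $m \geq (3n)^{5n}$.
  \end{enumerate}
\end{cor}

Corollary~\ref{cor:polarized} is a counterpart in characteristic $p$
to Birkar's theorem \cite[thm.~1.1]{Bir23}. Birkar allows $L$ to be a
Weil divisor, provided that $X$ is $\epsilon$-log canonical. We allow
arbitrary normal singularities, but need $L$ to be Cartier. For this
reason our bounds in (1) and (2) depend on $r$, and we do not obtain a
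bound for all varieties of general type.

The closest earlier results in characteristic $p$ concern low
dimensions. For surfaces, see \cite{Eke88, DF15, Wit17}. Zhang
\cite{Zha22} proved effective birationality for minimal terminal
threefolds of general type that are Gorenstein or irregular. Fano and
weak Fano threefolds are treated, under additional hypotheses, by Sato
\cite{Sat24} and Jiang \cite{Jia25, Jia26}, and R\"osler \cite{Roe26}
studies Seshadri constants of adjoint divisors on surfaces and
threefolds. In arbitrary dimension, Musta\c{t}\u{a} and Schwede
\cite{MS14} proved that a large Seshadri constant makes the adjoint
system birational. Our task is to supply the required lower bound for
the Seshadri constant.

\subsection{Outline of the paper}

The argument plays two estimates against each other. The first is the
criterion of Musta\c{t}\u{a} and Schwede, which we prove for Weil
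divisors in Section~\ref{sec:frob}. If $B$ has Seshadri constant
$\eps$ at the general point, the criterion yields a divisor
$G = K_X+2mB$, with $m$ of order $1/\eps$, whose sections contain local
coordinates.

In Section~\ref{sec:series} we show that derivatives with respect to
these coordinates have poles that are bounded in terms of $G$ and
$K_X$. This is a computation in codimension one, which explains why
the singularities of $X$ play no role.

The second estimate is proved in Section~\ref{sec:criterion}. By
differentiating sections, we show that the Seshadri constant of $G$ is
larger than $12n$. This is impossible if $\eps$ is small, and
Theorem~\ref{thm:criterion} follows. Theorem~\ref{thm:main} and
Corollary~\ref{cor:polarized} are deduced in Section~\ref{sec:main},
and birational boundedness in Section~\ref{sec:bounded}.

The strategy goes back to Demailly, and the zero estimate to Ein,
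Lazarsfeld and Nakamaye. Section~\ref{sec:att} says in detail what we
have taken from earlier work.

\section{A birationality criterion in positive characteristic}
\label{sec:frob}

From now on, $X$ is a normal projective variety of dimension
$n \geq 1$ over an algebraically closed field $\Bbbk$ of
characteristic $p>0$. Points are closed points. For a Weil divisor $D$
we write
$$
H^0(D) := \{ \varphi \in \Bbbk(X)^* \,|\, \divi \varphi + D \geq 0 \} \cup \{0\}.
$$
Since $X$ is normal, this is the space of sections of the line bundle
$\O(D)$ over $X_{\reg}$. If $V$ and $W$ are vector spaces of functions,
$VW$ denotes the span of all products, and $V^0 := \Bbbk$.

\begin{defn}[Seshadri constant at the general point]
  A Weil divisor $D$ \emph{generates $s$-jets} at $x \in X_{\reg}$ if
  the map $H^0(D) \to \O(D) \otimes \O_x/\fm_x^{s+1}$ is surjective.
  If $D$ is big, set
  $$
  \eps(D) := \sup \left\{ \frac{s}{m} \,\Big|\, m \geq 1,\ mD
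    \text{ generates $s$-jets at some point of } X_{\reg} \right\}.
  $$
\end{defn}

Generation of $s$-jets is an open condition on $x$, so that ``some
point'' may be replaced by ``a general point''.

\begin{lem}\label{lem:basic}
  If $D$ and $D'$ generate $s$-jets and $s'$-jets at $x$, then $D+D'$
  generates $(s+s')$-jets at $x$. If $D$ and $E$ are big and $a \geq 1$
  is an integer, then
  $$
  \eps(D) > 0, \qquad \eps(aD) = a \cdot \eps(D), \qquad \eps(D+E) \geq \eps(D).
  $$
\end{lem}

\begin{proof}
  Fix regular parameters and local trivializations at $x$. A divisor
  generates $s$-jets if and only if every monomial of degree at most
  $s$ is the initial form of a section. This gives the first
  assertion, and with it the homogeneity of $\eps$. The two
  inequalities hold because every big divisor has a multiple that
  generates $1$-jets at a general point.
\end{proof}

The next observation will be used twice.

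\begin{lem}\label{lem:expansion}
  Let $V, R \subset \O_x$ be vector subspaces, and let $I$ be the
  ideal generated by $V$. If $R \to \O_x/I$ is surjective and
  $0 \leq i < r$, then $V^iR + \cdots + V^{r-1}R$ surjects onto
  $I^i/I^r$.
\end{lem}

\begin{proof}
  The $\O_x/I$-module $I^j/I^{j+1}$ is generated by $V^j$. It is
  therefore the image of $V^jR$.
\end{proof}

\begin{lem}[Jets at two points]\label{lem:twopoints}
  Let $x \neq y$ be points of $X_{\reg}$ and let $s \geq 1$. Assume
  that $D$ generates $s$-jets at both points, and that $|D|$ separates
  them. If $r \geq s$, then
  $$
  H^0(2rD) \to \O(2rD) \otimes \bigl( \O_x/\fm_x^{rs} \oplus \O_y/\fm_y^{rs} \bigr)
  $$
  is surjective.
\end{lem}

\begin{proof}
  Dividing by a section that vanishes at neither point, we identify
  $H^0(D)$ with a space $R$ of functions that are regular at $x$ and
  $y$. Then $1 \in R$, so $R^j \subset R^{j+1}$ for all $j$. By
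  Nakayama's lemma, $V := R \cap \fm_y^s$ generates the ideal
  $\fm_y^s$.

  We claim that there is a function $\psi \in R^r \cap \fm_y^{rs}$
  with $\psi(x) \neq 0$. If some $w \in V$ does not vanish at $x$,
  take $\psi := w^r$. Otherwise, choose $u \in R$ with $u(y)=0$ and
  $u(x) \neq 0$. Then $u^s \in R^r \cap \fm_y^s$, and
  Lemma~\ref{lem:expansion} gives an element
  $\chi \in VR + \cdots + V^{r-1}R \subset R^r$ such that
  $\psi := u^s-\chi$ lies in $\fm_y^{rs}$. All elements of $V$ vanish
  at $x$, so $\psi(x) = u(x)^s \neq 0$. This proves the claim.

  Since $rD$ generates $rs$-jets at $x$, the products of $\psi$ with
  sections of $rD$ map onto $\O_x/\fm_x^{rs} \oplus 0$. Now exchange
  $x$ and $y$.
\end{proof}

\begin{prop}[cf.~\cite{MS14}]\label{prop:frob}
  Let $B$ be a big Weil divisor with $\eps(B) > 2n$. Then $K_X+B$
  generates $1$-jets at a general point, and $|K_X+B|$ is birational.
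\end{prop}

\begin{proof}
  Choose $m$ and $s > 2nm$ such that $mB$ generates $s$-jets at every
  point of a dense open set $U \subset X_{\reg}$. After shrinking $U$,
  some system $|m_0B|$ has no base points in $U$ and separates any two
  points of $U$. Replacing $(m,s)$ by $(bm+m_0, bs)$ for large $b$, we
  may assume that $|mB|$ itself separates any two points of $U$.

  Since $B$ is big, there is a number $j_0$ such that
  $H^0(K_X+jB) \neq 0$ for all $j \geq j_0$. Shrink $U$ so that each of
  the divisors $K_X+jB$ with $j_0 \leq j < j_0+2m$ has a section
  without zeros on $U$.

  Let $q = p^e$ be large, and write $q = 2rm+j$ with $j$ in this range.
  Then $r \geq s$ and $rs \geq nq$. Given points $x \neq y$ of $U$,
  let $\fa$ be one of the two ideal sheaves $\fm_x \cap \fm_y$ and
  $\fm_x^2$, and let $\fa^{[q]}$ be the ideal generated by the $q$-th
  powers of its elements. Looking at monomials, we find
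  $$
  \fm_x^{rs} \subset \fm_x^{nq} \subset \fm_x^{[q]}
  \qquad\text{and}\qquad
  \fm_x^{2rs} \subset \fm_x^{(n+1)q} \subset (\fm_x^2)^{[q]},
  $$
  and likewise at $y$. Lemma~\ref{lem:twopoints} in the first case,
  and Lemma~\ref{lem:basic} in the second, thus show that
  \begin{equation}\label{eq:upstairs}
    H^0(K_X+qB) \to \O(K_X+qB) \otimes \O_X/\fa^{[q]}
  \end{equation}
  is surjective.

  Let $F$ be the absolute Frobenius morphism of the smooth variety
  $X_{\reg}$. Its trace, twisted with $\O(B)$, is a surjection of
  $\O_{X_{\reg}}$-modules
  $$
  F^e_* \O(K_X+qB) \to \O(K_X+B).
  $$
  It maps $F^e_*\bigl(\fa^{[q]} \O(K_X+qB)\bigr) = \fa \cdot F^e_*\O(K_X+qB)$
  into $\fa \cdot \O(K_X+B)$. The surjectivity of \eqref{eq:upstairs}
  therefore implies that of
  $$
  H^0(K_X+B) \to \O(K_X+B) \otimes \O_X/\fa.
  $$
  Consequently, $|K_X+B|$ defines a morphism on $U$ which is injective
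  and has injective differential. The associated extension of function
  fields is separable and of separable degree one, hence trivial.
\end{proof}

\section{Moving parts and derivatives of linear series}
\label{sec:series}

The divisors that we need to differentiate are neither nef nor
$\Q$-Cartier. We will therefore do intersection theory with the moving
parts of their linear series. This section first collects the relevant
facts, and then estimates the poles of derivatives.

\begin{notation}
  Let $V \subset \Bbbk(X)$ be a non-zero subspace of finite dimension.
  Let $Y \to X$ be a birational morphism from a normal projective
  variety such that $V \cdot \O_Y$ is invertible, for example the
  normalized blow-up of the fractional ideal $V \cdot \O_X$. Define
  the Cartier divisor $M_V$ on $Y$ by $\O_Y(M_V) = V \cdot \O_Y$. It is
  base point free, and its formation commutes with pull-back to higher
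  models. We have $M_{V^r} = rM_V$, and $M_V \leq M_{V'}$ if
  $V \subset V'$.
\end{notation}

\begin{rem}\label{rem:monotone}
  Let $H$ and $P$ be nef Cartier divisors on a projective variety such
  that $E := H-P$ is effective. If $Z \not\subset \Supp E$ is a
  subvariety of dimension $d \geq 1$, then
  $$
  H^d \cdot Z - P^d \cdot Z = \sum_{j=0}^{d-1} H^j \cdot P^{d-1-j} \cdot E \cdot Z,
  $$
  and every summand on the right is non-negative.
\end{rem}

\begin{fact}[Fujita approximation, \protect{\cite[thm.~3.5]{LM09}}]\label{fact:fujita}
  Let $G$ be an effective Weil divisor, and let $W_k \subset H^0(kG)$
  be subspaces with $W_0 = \Bbbk$ and $W_kW_l \subset W_{k+l}$. Assume
  that $W_k$ defines a birational map for all large $k$, and set
  $$
  \vol(W_\bullet) := \limsup_{k \to \infty} \frac{\dim W_k}{k^n/n!}.
  $$
  If $\delta > 0$, then
  $M_{W_k}^n \geq k^n \bigl(\vol(W_\bullet)-\delta\bigr)$ for all
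  large $k$.
\end{fact}

To apply the cited theorem, regard $W_\bullet$ as a graded linear
series belonging to a Cartier divisor $G' \geq G$. The theorem, which
holds in any characteristic, gives the stated lower bound for
$\lim_r n! \cdot \dim (W_k^r)/r^n$. This limit is at most $M_{W_k}^n$,
because $W_k^r \subset H^0(rM_{W_k})$. None of these numbers changes
when $\Bbbk$ is enlarged, so we need not assume that $\Bbbk$ is
uncountable.

\begin{fact}[\protect{\cite[sects.~4.2, 4.3]{Ful98}}]\label{fact:mult}
  Let $\rho : Y \to X'$ be a birational morphism of projective
  varieties. Let $E$ be an effective Cartier divisor and $P$ a base
  point free Cartier divisor on $Y$. Assume that there are an open set
  $U \subset X'$ and a non-zero ideal $\fb \subset \O_U$ such that
  $\fb \cdot \O_Y = \O_Y(-E) \cong \O_Y(P)$ over $U$. Let
  $Z \subset X'$ be the closure of an irreducible component of the
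  zero set of $\fb$, of codimension $c$. Then $P^{c-1} \cdot E$ is
  represented by an effective cycle $\Gamma$ such that the coefficient
  of $Z$ in $\rho_*\Gamma$ is the Samuel multiplicity
  $e(\fb \O_{X',Z})$.
\end{fact}

Indeed, cut $E$ with $c-1$ general members of $|P|$. Over $U$, the
push-forward of this cycle represents the part of dimension $\dim Z$
of the Segre class of $\fb$, and the coefficient of $Z$ in that class
is the Samuel multiplicity.

We turn to derivatives. If $G$ generates $1$-jets at a point $x$, then
the following can be arranged by moving $G$ and $K_X$ in their linear
equivalence classes.

\begin{assumption}\label{ass:coord}
  The divisor $G$ is effective, $x \in X_{\reg}$ is not in its
  support, and $z_1, \ldots, z_n \in H^0(G)$ are regular parameters at
  $x$. The canonical divisor is
  $K_X = \divi(dz_1 \wedge \cdots \wedge dz_n)$. We set
  $J := K_X+(n+1)G$, and note that $x \notin \Supp J$.
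\end{assumption}

\begin{notation}
  The field $\Bbbk(X)$ is finite and separable over
  $\Bbbk(z_1, \ldots, z_n)$. There is thus a unique homomorphism of
  $\Bbbk$-algebras $T_z : \Bbbk(X) \to \Bbbk(X)[[\xi_1, \ldots, \xi_n]]$
  which is the identity modulo $\xi$ and sends $z_i$ to $z_i+\xi_i$.
  The \emph{Hasse derivatives} of $\varphi$ are the coefficients in
  $$
  T_z(\varphi) = \sum_{\alpha} \partial_z^{[\alpha]}\varphi \cdot \xi^\alpha.
  $$
\end{notation}

\begin{rem}\label{rem:order}
  If $\varphi$ is regular and $(z_1, \ldots, z_n)$ is \'etale at a
  point $y$, then the $\partial_z^{[\alpha]}\varphi$ are regular at
  $y$, and their values are the Taylor coefficients of $\varphi$. In
  particular, $\ord_y \varphi > l$ if and only if all Hasse derivatives
  with $|\alpha| \leq l$ vanish at $y$. Also,
  $\ord_y \partial_z^{[\alpha]}\varphi \geq \ord_y \varphi - |\alpha|$.
\end{rem}

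\begin{prop}[Poles of Hasse derivatives]\label{prop:poles}
  Under Assumption~\ref{ass:coord}, the divisor $J$ is effective. If
  $\varphi \in H^0(kG)$ and $|\alpha| \leq l$, then
  $\partial_z^{[\alpha]}\varphi \in H^0(kG+2lJ)$.
\end{prop}

\begin{proof}
  Both statements can be checked in codimension one. It is therefore
  enough to work on an affine open set $\Spec S \subset X_{\reg}$ with
  \'etale coordinates $y_1, \ldots, y_n$, on which $G$ has an equation
  $t$. Let $y_0$ be a new variable, set $S' := S[y_0^{\pm 1}]$, and
  consider the elements
  $$
  w_0 := y_0t, \qquad w_i := y_0tz_i \quad (1 \leq i \leq n)
  $$
  of $S'$. Let $\Lambda$ be the Jacobian matrix of
  $(w_0, \ldots, w_n)$ with respect to $(y_0, \ldots, y_n)$, and let
  $\delta \in S'$ be its determinant. The identity
  $$
  dw_0 \wedge \cdots \wedge dw_n = y_0^n\, t^{n+1}\, dy_0 \wedge dz_1 \wedge \cdots \wedge dz_n
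  $$
  shows that $\delta$ is $y_0^n$ times an equation of $J$. Hence
  $J \geq 0$.

  We have Taylor homomorphisms $T_y$ and $T_w$ on the fraction field of
  $S'$, with values in power series in $\eta_0, \ldots, \eta_n$ and in
  $\xi_0, \ldots, \xi_n$, respectively. The first maps $S'$ to
  $S'[[\eta]]$. Write
  $$
  T_y(w) = w + \Lambda\eta + Q(\eta),
  $$
  where $Q$ has coefficients in $S'$ and order at least two. By
  uniqueness, $T_w$ is obtained from $T_y$ by substituting for $\eta$
  the solution without constant term of $\Lambda\eta+Q(\eta) = \xi$.
  Put $\eta = \delta\eta'$ and $\xi = \delta^2\xi'$. After
  multiplication with $\delta^{-2}\adj(\Lambda)$, the equation reads
  $$
  \eta' + \adj(\Lambda) \cdot \delta^{-2} Q(\delta\eta') = \adj(\Lambda) \cdot \xi'.
  $$
  The left hand side has coefficients in $S'$, and its linear part is
  the identity. The solution $\eta'$ thus has entries in $S'[[\xi']]$.
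  It follows that
  \begin{equation}\label{eq:eisenstein}
    \delta^{2|\beta|} \cdot \partial_w^{[\beta]} f \in S'
    \qquad \text{for all $f \in S'$ and all $\beta$.}
  \end{equation}

  Take $f := w_0^k\varphi$, which lies in $S'$. When $\xi_0=0$, the
  map $T_w$ fixes $w_0$ and sends $z_i = w_i/w_0$ to $z_i+\xi_i/w_0$.
  Using uniqueness once more, we obtain
  $$
  \partial_w^{[(0,\alpha)]} f = w_0^{k-|\alpha|} \cdot \partial_z^{[\alpha]}\varphi.
  $$
  By \eqref{eq:eisenstein}, the poles of $\partial_z^{[\alpha]}\varphi$
  are bounded by $(k-|\alpha|)G+2|\alpha|J \leq kG+2lJ$.
\end{proof}

\section{Proof of Theorem~\ref*{thm:criterion}}
\label{sec:criterion}

In this section, $L$, $\Sigma$ and $B$ are as in
Theorem~\ref{thm:criterion}. Section~\ref{sec:reduction} reduces the
theorem to a lower bound for the Seshadri constant of a divisor $G$
that generates $1$-jets. To prove this bound, we consider in
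Section~\ref{sec:vanishing} all sections of $kG$ that vanish to high
order at a given point $x$, together with their derivatives. The main
step is Section~\ref{sec:isolated}, where we show that $x$ is an
isolated common zero of these derivatives. Section~\ref{sec:end} turns
this into the generation of jets.

\subsection{Reduction to a divisor that generates $1$-jets}
\label{sec:reduction}

\begin{prop}\label{prop:key}
  Let $G$ be a Weil divisor that generates $1$-jets at a general
  point. If $G-K_X$ and $G-L$ are big, then $\eps(G) > 12n$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}, assuming Proposition~\ref{prop:key}]
  The divisor $B = (B-L)+L$ is big, so $\eps(B)>0$. Let $m$ be the
  smallest positive integer with $m \cdot \eps(B) > 2n$. By
  Proposition~\ref{prop:frob}, it suffices to show that $m=1$.

  Suppose that $m \geq 2$, and set $G := K_X+2mB$.
  Proposition~\ref{prop:frob} applies to $mB$ and to $2mB$. It shows
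  that $K_X+mB$ has a non-zero section and that $G$ generates $1$-jets
  at a general point. The divisors
  $$
  G-K_X = 2mB \qquad\text{and}\qquad G-L = (K_X+mB)+(m-1)B+(B-L)
  $$
  are big, so that $\eps(G) > 12n$ by Proposition~\ref{prop:key}. On
  the other hand, the divisor $(2m+2)B-G = B+(B-K_X)$ is big.
  Lemma~\ref{lem:basic} and the minimality of $m$ give
  $$
  \eps(G) \leq (2m+2) \cdot \eps(B) \leq \frac{2m+2}{m-1} \cdot 2n \leq 12n,
  $$
  a contradiction.
\end{proof}

It remains to prove Proposition~\ref{prop:key}.

\subsection{The Seshadri estimate: setup of notation}
\label{sec:setup}

We use the constants
$$
\lambda := 2n+4, \qquad \kappa := 1+\lambda(n-1) = 2n^2+2n-3, \qquad N := 12n\kappa+n.
$$
They satisfy $1 \leq \kappa \leq \frac{7}{3}n^2$ and $N+1 \leq 30n^3$,
and therefore
\begin{equation}\label{eq:constants}
  \kappa^n(N+1)^n \leq (70n^5)^n < c_n.
\end{equation}

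Choose an integer $a \geq 1$ such that $aL$ is Cartier and
$$
a(G-L) \sim A+E_1, \qquad a(G-K_X) \sim E_2,
$$
with $A$ an ample Cartier divisor and $E_1$, $E_2$ effective. Since
$\Sigma$ is dense, it contains a smooth point $x$ outside of $E_1$ and
$E_2$ at which $G$ generates $1$-jets. We arrange that
Assumption~\ref{ass:coord} holds at $x$.

\begin{notation}
  Set $R_k := H^0(kG)$. As $G$ is effective, these spaces increase
  with $k$ and contain the constants. Set $v := \vol(R_\bullet)$, and
  $$
  U := X_{\reg} \setminus \Supp(G+J+E_1+E_2).
  $$
  This is a neighborhood of $x$ on which $(z_1, \ldots, z_n)$ is
  \'etale. Finally, choose a function $g \in \Bbbk(X)^*$ with
  $\divi g + a(G-K_X) = E_2$. It is a unit on $U$.
\end{notation}

The divisor $A' := aG-E_1$ is linearly equivalent to $aL+A$. It is
thus Cartier and ample, and its support is disjoint from $U$. Since $L$
is nef and $x \in \Sigma$, every subvariety $Z \ni x$ of dimension
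$d \geq 1$ satisfies
\begin{equation}\label{eq:degree}
  (A')^d \cdot Z \geq a^d \, L^d \cdot Z \geq a^d c_n.
\end{equation}
We have $H^0(jA') \subset R_{ja}$ for all $j \geq 0$. It follows that
$R_k$ defines a birational map for all large $k$, and that
\begin{equation}\label{eq:volume}
  v \geq (A')^n/a^n \geq c_n > (N+1)^n.
\end{equation}

\subsection{The Seshadri estimate: sections that vanish at $x$}
\label{sec:vanishing}

Consider the graded linear series
$$
W_k := \{ \varphi \in R_k \,|\, \ord_x \varphi \geq Nk \}.
$$
Vanishing to order $Nk$ imposes at most $\binom{Nk+n-1}{n}$ conditions,
so that $\vol(W_\bullet) \geq v-N^n$.

The same count and \eqref{eq:volume} give a number $k' \geq 1$ and a
non-zero $\varphi_0 \in R_{k'}$ with $\ord_x \varphi_0 \geq (N+1)k'$.
For $b := \lceil Nk/((N+1)k') \rceil$, the space $W_k$ contains
$\varphi_0^b \cdot R_{k-bk'}$, and $k-bk'$ tends to infinity with $k$.
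Hence $W_k$ defines a birational map for all large $k$, and
Fact~\ref{fact:fujita} applies. We fix a multiple $k$ of $a$ which is
so large that $\frac{k}{a}A'$ is base point free and that $W := W_k$
satisfies
\begin{equation}\label{eq:fujita}
  M_W^n \geq k^n \bigl(v-N^n-1\bigr).
\end{equation}

\begin{notation}
  For $0 \leq i \leq n-1$, let $W^{(i)}$ be the span of the functions
  $\partial_z^{[\alpha]}\varphi$ with $\varphi \in W$ and
  $|\alpha| \leq ik$. Let $\fb_i \subset \O_U$ be the ideal generated
  by $W^{(i)}$, and $Z_i \subset U$ its zero set. Finally, set
  $$
  k_i := (1+\lambda i)k \qquad\text{and}\qquad
  V_i := g^{2ik/a} \cdot W^{(i)} + W^{1+\lambda i}.
  $$
\end{notation}

By Remark~\ref{rem:order},
\begin{equation}\label{eq:Zi}
  Z_i = \{ y \in U \,|\, \ord_y \varphi > ik \text{ for all } \varphi \in W \}.
\end{equation}
Since $W \neq 0$ and $N > n-1$, we have
$x \in Z_{n-1} \subset \cdots \subset Z_0 \subsetneq U$.

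The next lemma says that $V_i$ has almost the same volume as the
complete series. We have no upper bound for $v$, so it is essential
that $v$ does not appear in the estimate.

\begin{lem}\label{lem:loss}
  The space $V_i$ is contained in $R_{k_i}$ and generates the ideal
  $\fb_i$ on $U$. Moreover,
  $$
  M_{R_{k_i}}^n - M_{V_i}^n \leq k_i^n \bigl(N^n+1\bigr).
  $$
\end{lem}

\begin{proof}
  By Proposition~\ref{prop:poles}, the poles of the functions in
  $g^{2ik/a} \cdot W^{(i)}$ are bounded by
  $$
  2ik(G-K_X) + kG + 2ik\bigl(K_X+(n+1)G\bigr) = k_iG.
  $$
  The space $W^{1+\lambda i}$ also lies in $R_{k_i}$. It is contained
  in $\fb_i$, because $W \subset W^{(i)}$. As $g$ is a unit on $U$,
  the first two assertions follow.

  The push-forward of $M_{R_{k_i}}$ to $X$ is at most $k_iG$, so that
  $H^0(rM_{R_{k_i}}) \subset R_{rk_i}$ for all $r$. Asymptotic
  Riemann-Roch then gives $M_{R_{k_i}}^n \leq k_i^n v$. On the other
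  hand, $M_{V_i} \geq (1+\lambda i)M_W$. By Remark~\ref{rem:monotone}
  and \eqref{eq:fujita}, we obtain $M_{V_i}^n \geq k_i^n(v-N^n-1)$.
\end{proof}

\subsection{The Seshadri estimate: isolating the base point}
\label{sec:isolated}

\begin{lem}\label{lem:isolated}
  The point $x$ is an isolated point of $Z_{n-1}$.
\end{lem}

\begin{proof}
  Suppose not. The $n$ numbers
  $\dim_x Z_0 \geq \cdots \geq \dim_x Z_{n-1}$ then lie between $1$
  and $n-1$. Two consecutive ones must agree, say
  $\dim_x Z_i = \dim_x Z_{i+1} = d \geq 1$. Let $Z \subset X$ be the
  closure of a $d$-dimensional component of $Z_{i+1}$ through $x$. Then
  $Z \cap U$ is also an irreducible component of $Z_i$. Set
  $c := n-d \geq 1$.

  By \eqref{eq:Zi} and Remark~\ref{rem:order}, all functions in
  $W^{(i)}$ vanish to order at least $k$ at every point of $Z \cap U$.
  The order of a function along $Z$ is its order at a general point of
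  $Z$. In the regular local ring $\O_{X,Z}$ of dimension $c$, the
  ideal $\fb_i$ is therefore primary to the maximal ideal and
  contained in its $k$-th power. Hence
  \begin{equation}\label{eq:samuel}
    e(\fb_i\O_{X,Z}) \geq k^c.
  \end{equation}

  Let $\pi : X' \to X$ be the normalized blow-up of
  $R_{k_i} \cdot \O_X$, and set $H := M_{R_{k_i}}$. Since $R_{k_i}$
  generates $\O_U$, the morphism $\pi$ is an isomorphism over $U$ and
  the support of $H$ does not meet $\pi^{-1}(U)$. Let $Z' \subset X'$
  be the strict transform of $Z$. The divisor $\frac{k_i}{a}A'$ is
  base point free, and its sections lie in $R_{k_i}$. It follows that
  $H - \frac{k_i}{a}\pi^*A'$ is effective. Its support does not meet
  $\pi^{-1}(U)$, and so does not contain $Z'$.
  Remark~\ref{rem:monotone} and \eqref{eq:degree} give
  \begin{equation}\label{eq:HZ}
    H^d \cdot Z' \geq (k_i/a)^d \, (A')^d \cdot Z \geq k_i^d c_n.
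  \end{equation}

  Now let $\rho : Y \to X'$ be the normalized blow-up of
  $V_i \cdot \O_{X'}$. Set $P := M_{V_i}$ and $E := \rho^*H-P$. By
  Lemma~\ref{lem:loss}, the divisor $E$ is effective, and over $U$ we
  have $\O_Y(P) = \O_Y(-E) = \fb_i \cdot \O_Y$. We obtain
  \begin{align*}
    k_i^n \bigl(N^n+1\bigr) & \geq H^n-P^n
    && \text{Lemma~\ref{lem:loss}} \\
    & \geq (\rho^*H)^d \cdot P^{c-1} \cdot E
    && \text{Remark~\ref{rem:monotone}} \\
    & \geq e(\fb_i\O_{X,Z}) \cdot (H^d \cdot Z')
    && \text{Fact~\ref{fact:mult}, $H$ nef} \\
    & \geq k^c \, k_i^d \, c_n
    && \text{\eqref{eq:samuel}, \eqref{eq:HZ}.}
  \end{align*}
  Since $k_i/k \leq \kappa$, this implies
  $c_n \leq \kappa^c(N^n+1) \leq \kappa^n(N+1)^n$, contrary to
  \eqref{eq:constants}.
\end{proof}

\subsection{The Seshadri estimate: end of proof}
\label{sec:end}

Let $I \subset \O_x$ be the stalk of $\fb_{n-1}$. It is generated by
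$V := V_{n-1} \subset R_{\kappa k}$, and is $\fm_x$-primary by
Lemma~\ref{lem:isolated}. By Remark~\ref{rem:order}, we have
$I \subset \fm_x^s$ for
$$
s := (N-n+1)k = (12n\kappa+1)k.
$$
The space $R_b$ contains all polynomials of degree at most $b$ in
$z_1, \ldots, z_n$. We can thus fix $b$ such that $R_b \to \O_x/I$ is
surjective. For any $r \geq 1$, Lemma~\ref{lem:expansion} shows that
$$
R_b + VR_b + \cdots + V^{r-1}R_b \subset R_{b+r\kappa k}
$$
surjects onto $\O_x/I^r$, and hence onto $\O_x/\fm_x^{rs}$. In other
words, $(b+r\kappa k)G$ generates $(rs-1)$-jets at $x$. Letting $r$
tend to infinity, we find
$$
\eps(G) \geq \frac{s}{\kappa k} > 12n.
$$
Proposition~\ref{prop:key} is proved, and with it
Theorem~\ref{thm:criterion}. \qed

\subsection{Attributions}
\label{sec:att}

The circular form of the argument is Demailly's \cite{Dem93}. On a
complex manifold with an ample line bundle, he uses an adjoint bundle
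that generates $1$-jets to bound the negativity of the tangent bundle,
and uses this bound in turn to improve the generation of jets. Ein,
Lazarsfeld and Nakamaye \cite{ELN96} gave an algebraic version of his
method. We follow them in using the full series of sections that
vanish at a point, and in estimating the loss of volume along a
component common to two multiplicity loci. The same pigeonhole argument
appears in \cite{EKL95}.

Proposition~\ref{prop:frob} takes the place of the vanishing theorem
in these papers. For line bundles on smooth varieties it is due to
Musta\c{t}\u{a} and Schwede \cite{MS14}. Murayama \cite{Mur18, Mur19}
extended their method to higher jets and to more general divisors and
varieties. The proof in Section~\ref{sec:frob} is their trace argument.
The substitution in the proof of Proposition~\ref{prop:poles} is the
classical one from Eisenstein's theorem on the denominators of
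algebraic power series.

Our argument departs from \cite{Dem93, ELN96} in that no twist of the
tangent sheaf is required to be nef or globally generated. Instead, we
bound the poles of Hasse derivatives in codimension one, and compare
moving parts on birational models. This is what makes it possible to
treat divisors that are not ample on varieties that have no known
resolution.

\section{Proofs of Theorem~\ref*{thm:main} and Corollary~\ref*{cor:polarized}}
\label{sec:main}

Observe that
\begin{equation}\label{eq:final}
  2c_n+4 \leq 3c_n \leq (240n^5)^n \leq (3n)^{5n}.
\end{equation}
Theorem~\ref{thm:main} is thus contained in the following slightly
sharper statement.

\begin{thm}\label{thm:main2}
  In the setup of Theorem~\ref{thm:main}, the system $|2K_X+mL+M|$ is
  birational for all $m \geq 2c_n+2$.
\end{thm}

\begin{proof}
  Write $aL \sim A+E$ with $A$ ample and $E$ effective. Both divisors
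  are Cartier. If $Z \not\subset \Supp E$ is a subvariety of dimension
  $d \geq 1$, then $a^d L^d \cdot Z \geq A^d \cdot Z > 0$ by
  Remark~\ref{rem:monotone}. Since $L$ is Cartier, it follows that
  $L^d \cdot Z \geq 1$. The divisor $c_nL$ therefore satisfies the
  numerical hypothesis of Theorem~\ref{thm:criterion}, with
  $\Sigma = X \setminus \Supp E$.

  Let $\tau$ be the smallest non-negative integer for which
  $K_X+\tau L$ is big. It exists because $L$ is big.
  Theorem~\ref{thm:criterion}, applied to $B = K_X+(\tau+c_n)L$, shows
  that $2K_X+(\tau+c_n)L$ has a non-zero section. If we had
  $\tau \geq c_n+3$, then
  $$
  2\bigl(K_X+(\tau-1)L\bigr) = \bigl(2K_X+(\tau+c_n)L\bigr) + (\tau-c_n-2)L
  $$
  would be big, contrary to the choice of $\tau$. Hence
  $\tau \leq c_n+2$.

  Now let $m \geq 2c_n+2$ and $B := K_X+mL+M$. Then $B-K_X$ is
  pseudo-effective, and
  $$
  B-c_nL = (K_X+\tau L) + (m-c_n-\tau)L + M
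  $$
  is big. A second application of Theorem~\ref{thm:criterion} shows
  that $|K_X+B|$ is birational.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polarized}]
  We have
  \begin{align*}
    mL+M & = 2K_X + (m-2)L + \bigl(M+2(L-K_X)\bigr), \\
    K_X+mL+M & = 2K_X + (m-1)L + \bigl(M+(L-K_X)\bigr).
  \end{align*}
  In each line the last summand is pseudo-effective, and
  $m-2 \geq 2c_n+2$ by \eqref{eq:final}. Theorem~\ref{thm:main2} gives
  the first assertion.

  For (1) and (2), take $m = (3n)^{5n}$, $L = \pm rK_X$ and
  $M = \pm(j-mr)K_X$. Both $M$ and $L-K_X$ are non-negative multiples
  of the big divisor $\pm K_X$. In case (3), the divisor $L-K_X$ is a
  sum of pseudo-effective divisors.
\end{proof}

\section{A consequence for birational boundedness}
\label{sec:bounded}

Theorem~\ref{thm:main} bounds the birational type of $X$ in terms of
the two numbers that appear in Matsusaka's big theorem.

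\begin{cor}\label{cor:bounded}
  Let $X$ and $L$ be as in Theorem~\ref{thm:main}, and set
  $m := (3n)^{5n}$. Then $X$ is birational to a hypersurface in
  $\P^{n+1}$ of degree at most
  $$
  \frac{\bigl(2K_X \cdot L^{n-1} + m\,L^n\bigr)^n}{(L^n)^{n-1}}.
  $$
  If $L-K_X$ is pseudo-effective, this number is at most
  $(m+2)^n \cdot L^n$.
\end{cor}

\begin{proof}
  Set $D := 2K_X+mL$, and let $P := M_{H^0(D)}$ on a suitable model
  $\pi : Y \to X$. By Theorem~\ref{thm:main}, the system $|D|$ maps $X$
  birationally onto a variety of degree $P^n$. Since $\pi_*P \leq D$
  and $L$ is nef, the Khovanskii-Teissier inequality for nef divisors,
  \cite[thm.~1.6.1, rem.~1.6.5]{Laz04}, gives
  $$
  P^n \cdot (L^n)^{n-1} \leq \bigl(P \cdot (\pi^*L)^{n-1}\bigr)^n \leq \bigl(D \cdot L^{n-1}\bigr)^n.
  $$
  A general linear map to $\P^{n+1}$ sends the image birationally onto
  a hypersurface, and does not increase the degree. If $L-K_X$ is
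  pseudo-effective, then $K_X \cdot L^{n-1} \leq L^n$, which gives the
  last statement.
\end{proof}

Hypersurfaces of bounded degree are parametrized by a scheme of finite
type over $\mathbb{Z}$. For fixed $n$ and $r$, the varieties in
Corollary~\ref{cor:polarized}(1) and (2) with bounded $|K_X^n|$ are
therefore birationally bounded, simultaneously in all positive
characteristics. So are the varieties in
Corollary~\ref{cor:polarized}(3) that carry a nef and big Cartier
divisor of bounded volume.

In the proof of Theorem~\ref{thm:main}, the assumption that $L$ is
Cartier serves to bound the degrees of subvarieties from below. We have
no substitute for it, and our method gives no upper bound for volumes.
This leaves the following questions.

\begin{question}
  Does Corollary~\ref{cor:polarized} hold in every characteristic for
  nef and big Weil divisors on $\epsilon$-log canonical varieties, with
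  a bound that depends only on $n$ and $\epsilon$?
\end{question}

\begin{question}
  Is $(-K_X)^n$ bounded on smooth weak Fano varieties of dimension $n$,
  in every characteristic? By Corollary~\ref{cor:bounded}, these
  varieties would then be birationally bounded.
\end{question}

\begin{question}
  Can the constant $(3n)^{5n}$ in Theorem~\ref{thm:main} be replaced by
  a polynomial in $n$?
\end{question}

\end{document}
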